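\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1|#2\rangle}

\begin{document}
\title[Quantum noises]{On Quantum Noises\\ and their L\'evy--It\^o decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum noise is defined as a continuous tensor product of von Neumann algebras over an atomless $\sigma$-complete Boolean algebra. No state, moments or differentials are assumed. It is proved that every such noise with separable predual is generated by an It\^o algebra in a Fock space, and is the tensor product of a vacuum noise, a thermal Wiener noise and a quantum Poisson noise. Complete isomorphism invariants are given. In particular, every atomless complete Boolean algebra of type I factors on a separable Hilbert space is of Fock type, which completes the classification begun by Araki and Woods in 1966. Commutative and tracial noises are considered as examples.
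\end{abstract}
\maketitle

\section{Introduction}

A classical process with independent increments is built from two kinds of noise, the Wiener process $w$ and the compensated Poisson process $m$. They are distinguished by their It\^o tables
\begin{equation*}
(\mathrm{d}w)^2=\mathrm{d}t,\qquad (\mathrm{d}m)^2=\mathrm{d}m+\mathrm{d}t,\qquad \mathrm{d}w\,\mathrm{d}m=0 .
\end{equation*}
The L\'evy--It\^o theorem does not assume these tables. It starts from independence and continuity, with no condition on moments, and finds the Wiener process and the Poisson random measure inside the given process.

Quantum theory has more tables. For the vacuum noise of Hudson and Parthasarathy \cite{HP} the product of the annihilation and creation differentials is $\mathrm{d}t$ in one order and zero in the other. For a thermal Wiener noise it is a positive multiple of $\mathrm{d}t$ in both orders. There are also quantum Poisson noises, whose jumps are marked by a noncommutative algebra \cite{FM,CJ}. Belavkin \cite{B92,B98} collected all such tables in the notion of an It\^o $\star$-algebra. He proved in \cite{B98} that an It\^o algebra with a quotient identity, in particular one of finite dimension, is the orthogonal sum of a Brownian and a L\'evy algebra. He treated normed algebras of infinite dimension in \cite{B98b}.

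These results begin with a table, and so with a state and a supply of differentials having all moments. Two questions remain. Does independence alone produce a state, a Fock space and an It\^o algebra? And does the whole algebra of observables of the noise then split into Wiener and Poisson factors?

The first question goes back to Araki and Woods \cite{AW}, who studied complete Boolean algebras of type I factors. They identified the atomic ones with infinite tensor products. They identified the atomless ones with Fock spaces under the hypothesis that the factorizable vectors are total. Vidmar \cite{V} showed that one factorizable vector is enough. As far as we know, the existence of that vector has remained open. For commutative algebras with a given product probability, the corresponding problem was posed by Feldman \cite{F} and solved by Tsirelson \cite{T}.

In this paper both questions are answered for arbitrary von Neumann algebras with separable predual. We shall show that every noise has the form
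\begin{equation}
\mathcal{V}(\h_v)\otimes\mathcal{W}(K)\otimes\mathcal{P}(M,\omega). \label{main}
\end{equation}
Here $\mathcal{V}(\h_v)$ is the vacuum noise, consisting of all bounded operators on a Fock space. The factor $\mathcal{W}(K)$ is the Wiener noise of a standard real subspace $K$. The factor $\mathcal{P}(M,\omega)$ is the Poisson noise of a von Neumann algebra $M$ of jumps with a weight $\omega$, which plays the part of the L\'evy measure. The data $\h_v,K,M$ are unique, and $\omega$ is unique up to a square-integrable change of its square root (Theorem \ref{T3}).

It is essential that the noise be defined on a $\sigma$-complete algebra of regions, such as the Borel sets modulo null sets. Over finite unions of intervals there are non-Fock examples, due to Powers \cite{P} and to Tsirelson and Vershik \cite{TV}.

In the next section we construct the product state and the Fock space. The idea is to exchange two copies of the system over a region. These exchanges are automatically continuous, and the product test of Harrow and Montanaro \cite{HM}, whose bound does not depend on the number of factors, turns their continuity into a factorizable vector. In Section 3 we extract an It\^o algebra from the bounded observables and decompose the noises which have a faithful product state. In Section 4 we show that the vacuum factor is the only obstruction to such a state.

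\section{Representations of quantum noises}

All Hilbert spaces are separable, with scalar products linear on the right. All von Neumann algebras have separable preduals, and their tensor products are the spatial ones. Let $\B$ be an atomless $\sigma$-complete Boolean algebra, with complement $A\mapsto\bar A$. Partitions are finite. Limits and cluster points over partitions refer to the net ordered by refinement.

\begin{definition}
A \emph{quantum noise} over $\B$ is a von Neumann algebra $N$ with unital von Neumann subalgebras $N_A$, $A\in\B$, such that $N_0=\C$, $N_1=N$, $N_A\neq\C$ for $A\ne0$, and:
\begin{itemize}
\item[(I)] for disjoint $A,B$ the multiplication extends to an isomorphism of $N_A\otimes N_B$ onto $N_{A\vee B}$;
\item[(C)] if $A_n\uparrow A$ then the $N_{A_n}$ generate $N_A$, and if $A_n\downarrow0$ then $\bigcap_n N_{A_n}=\C$.
\end{itemize}
An isomorphism of noises is an isomorphism $N\to\tilde N$ carrying each $N_A$ onto $\tilde N_A$. A \emph{product state} is a normal state which factorizes over $N_A\otimes N_{\bar A}$ for every $A$.
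\end{definition}

We first consider a noise $(R_A)$ with $R_1=\mathcal{B}(H)$. This includes the atomless complete Boolean algebras of type I factors of \cite{AW}. Here $R_A=\mathcal{B}(H_A)\otimes1$, and $H=\bigotimes_{C\in\pi}H_C$ for every partition $\pi$. A vector or an operator is called \emph{factorizable} if it is a simple tensor with respect to $H_A\otimes H_{\bar A}$ for every $A$. For a fixed $A$ the simple tensors form a weakly closed set, both among vectors and among operators, since they are characterized by the vanishing of $2\times2$ minors.

Let $F_A\in R_A\otimes R_A$ be the unitary on $H\otimes H$ which exchanges the two copies of $H_A$. If $\psi$ is a unit vector with reduced density matrix $\rho_A$ on $H_A$, then
\begin{equation}
F_AF_B=F_{A\triangle B},\qquad \ip{\psi\otimes\psi}{F_A(\psi\otimes\psi)}=\operatorname{Tr}\rho_A^2>0 . \label{flip}
\end{equation}
Let $P_A$ be the projection onto the vectors fixed by all $F_B$ with $B\le A$. These projections commute with all $F_B$, and $P_{A\vee B}=P_AP_B$.

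\begin{lemma}\label{L1}
If $A_n\downarrow0$, then $P_{A_n}\to1$ strongly.
\end{lemma}

\begin{proof}
Let $(B_n)$ be a disjoint sequence with supremum $1$, and put $B(S)=\bigvee_{n\in S}B_n$. The map $S\mapsto F_{B(S)}$ is a homomorphism from the compact group $\mathbb{Z}_2^{\mathbb{N}}$ to the unitary group of $H\otimes H$, which is Polish in the strong topology.

Its graph is closed. Indeed, suppose $S_k\to S$ and $F_{B(S_k)}\to U$. For fixed $n$ and large $k$ we have $n\notin S_k\triangle S$, so $UF_{B(S)}$ commutes with $R_{B_n}\otimes R_{B_n}$. These algebras generate $\mathcal{B}(H\otimes H)$ by (C). Hence $U=\lambda F_{B(S)}$ with $|\lambda|=1$, and the positivity in (\ref{flip}) forces $\lambda=1$.

A homomorphism of Polish groups with closed graph is Borel, and therefore continuous \cite[14.12, 9.10]{K}. It follows that $F_{B_n}\to1$ for every disjoint sequence. Taking successive differences, we also get $F_{D_n}\to1$ whenever $D_n\downarrow0$.

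Fix $\Psi\in H\otimes H$ and $\varepsilon>0$. Suppose that for every $n$ there is $B\le A_n$ with $\|F_B\Psi-\Psi\|>\varepsilon$. Since $F_{B\wedge A_k}\to1$, the element $B\setminus A_k$ has the same property for large $k$. Recursively we obtain a disjoint sequence of such elements, which is impossible. Thus $\sup_{B\le A_n}\|F_B\Psi-\Psi\|\to0$. The lemma follows, because $P_A\Psi$ is the element of least norm in the closed convex hull of $\{F_B\Psi:B\le A\}$.
\end{proof}

\begin{lemma}\label{L2}
The algebra $\B$ carries a strictly positive $\sigma$-additive probability $\mu$.
\end{lemma}

\begin{proof}
Take a faithful normal state $\rho$ on $\mathcal{B}(H\otimes H)$ and put $\nu(A)=\rho(1-P_A)$. This function is monotone, is positive for $A\ne0$, and tends to zero along sequences decreasing to $0$. Hence it tends to zero along disjoint sequences, and every disjoint family in $\B$ is countable.

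Let $C_1,\dots,C_n$ be a partition of some $A\ne0$. Give $C_i$ the mass $\rho(p_i)$, where $p_i=(1-P_{C_i})P_{C_1}\cdots P_{C_{i-1}}$. The $p_i$ are orthogonal projections with sum $1-P_A$, and $p_i\le1-P_B$ if $C_i\le B$. So the total mass is $\nu(A)$, and a union $B$ of cells has mass at most $\nu(B)$. A cluster point over partitions is a nonzero additive measure below $A$ dominated by $\nu$. It is therefore $\sigma$-additive.

After the union of a maximal disjoint family of null elements is removed, this measure is strictly positive below a nonzero part of $A$. A maximal disjoint family of such parts is countable and has supremum $1$. A weighted sum of their measures gives $\mu$.
\end{proof}

Since $\B$ has no atoms, there are partitions whose cells have arbitrarily small measure. Also
\begin{equation}
P_A\to1\quad\text{strongly as }\mu(A)\to0. \label{small}
\end{equation}
To see this, pass to a sequence with $\sum\mu(A_n)<\infty$ and apply Lemma \ref{L1} to $\bigvee_{k\ge n}A_k$.

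The next lemma is a form of the product test of \cite{HM}. The induction is that of Soleimanifar and Wright \cite{SW}.

\begin{lemma}\label{L3}
For a unit vector $\psi\in H_1\otimes\dots\otimes H_n$ put
$$t(\psi)=\Big\|\prod_i\tfrac12(1+F_i)(\psi\otimes\psi)\Big\|^2,$$
where $F_i$ exchanges the two copies of $H_i$. Let $w(\psi)$ be the supremum of $|\ip{\chi}{\psi}|^2$ over unit simple tensors $\chi$. Then $w(\psi)\ge2t(\psi)-1$.
\end{lemma}

\begin{proof}
For $n=1$ both sides equal $1$. For $n>1$ take a Schmidt decomposition $\psi=\sum\lambda_i^{1/2}a_i\otimes b_i$ with $a_i\in H_1$. Then
\begin{equation*}
\tfrac12(1+F_1)(\psi\otimes\psi)=\sum_i\lambda_i(a_i\otimes a_i)\otimes(b_i\otimes b_i)+\sum_{i<k}(\lambda_i\lambda_k)^{1/2}a_{ik}\otimes b_{ik},
\end{equation*}
where $a_{ik}=(a_i\otimes a_k+a_k\otimes a_i)/\sqrt2$, and likewise for $b_{ik}$. The first factors are orthonormal, so $t(\psi)\le\sum\lambda_i^2t(b_i)+\frac12(1-\sum\lambda_i^2)$. Clearly $\lambda_iw(b_i)\le w(\psi)$. By induction,
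\begin{equation*}
2t(\psi)-1\le\sum\lambda_i^2\,(2t(b_i)-1)\le\sum\lambda_i^2w(b_i)\le w(\psi).\qedhere
\end{equation*}
\end{proof}

Let $\h$ be a Hilbert space with a \emph{spectral measure}, that is, a $\sigma$-additive projection-valued measure $E$ on $\B$ with $E(1)=1$. Put $\h_A=E(A)\h$ and $f_A=E(A)f$. The symmetric Fock space $\Gamma(\h)$ is the closed span of the exponential vectors $\ex(f)$, with $\ip{\ex(f)}{\ex(g)}=e^{\ip fg}$. Its vacuum is $\ex(0)$, and $\Gamma(\h)=\bigotimes_{C\in\pi}\Gamma(\h_C)$. Second quantization is given by $\Gamma(v)\ex(f)=\ex(vf)$.

\begin{theorem}\label{T1}
Every noise $(R_A)$ with $R_1=\mathcal{B}(H)$ has a factorizable unit vector. For each such vector $\Omega$ there is a unitary $H\to\Gamma(\h)$ which takes $\Omega$ to the vacuum and every $R_A$ onto $\mathcal{B}(\Gamma(\h_A))\otimes1$.
\end{theorem}

\begin{proof}
Fix a unit vector $\psi$. By (\ref{small}) there is a partition $A_1,\dots,A_r$ of $1$ with $\|P_{A_i}(\psi\otimes\psi)\|^2\ge7/8$ for all $i$. Let $A$ be one of the $A_i$. The vector $P_A(\psi\otimes\psi)$ is fixed by all $F_B$, $B\le A$, and by the full exchange. Hence it is also fixed by $F_{\bar A}$. So $t(\psi)\ge7/8$ for the decomposition $H_{\bar A}\otimes\bigotimes_{C\in\pi}H_C$, whatever the partition $\pi$ of $A$.

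By Lemma \ref{L3} there is a unit simple tensor $\chi_\pi$ for this decomposition with $|\ip{\chi_\pi}{\psi}|^2\ge1/2$. A weak cluster point $\chi$ of these vectors is nonzero, and it is simple in $H_B\otimes H_{\bar B}$ for every $B\le A$. Thus $\chi=\chi_A\otimes\chi'$ with $\chi_A\in H_A$ factorizable. The tensor product of the $\chi_{A_i}$ is a nonzero factorizable vector in $H$.

The second assertion is the theorem of \cite{AW,V}. We include a proof, using Tsirelson's method of random regions \cite{T}. Let $Q_A$ be the projection onto $\overline{R_{\bar A}\Omega}=\Omega_A\otimes H_{\bar A}$. Then $Q_{A\vee B}=Q_AQ_B$. By (C) and the argument for (\ref{small}), $Q_A\to1$ strongly as $\mu(A)\to0$. The commuting operators
\begin{equation*}
n_\pi=\sum_{C\in\pi}(1-Q_C)
\end{equation*}
count the occupied cells, and they increase under refinement.

Let $B$ be the union of cells of $\pi$ chosen independently with probability $\varepsilon$. The mean of $\mu(B)$ is $\varepsilon$, and the mean of $Q_B$ is $(1-\varepsilon)^{n_\pi}$. Hence $(1-\varepsilon)^{n_\pi}\to1$ strongly as $\varepsilon\to0$, uniformly in $\pi$. Since $(1-\varepsilon)^{n_\pi}\le1_{\{n_\pi\le k\}}+(1-\varepsilon)^k$, the projections $Z_k=\inf_\pi1_{\{n_\pi\le k\}}$ increase to $1$.

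Let $\h$ be the space of vectors $\xi$ with $n_\pi\xi=\xi$ for all $\pi$. Then $E(A)=(1-Q_A)|_\h$ is a spectral measure, and $\h_A\subseteq H_A\otimes\Omega_{\bar A}$. Consider the vectors
\begin{equation}
x_1\cdots x_k\Omega,\qquad x_i\in R_{C_i},\quad x_i\Omega\in\h_{C_i}, \label{prod}
\end{equation}
where $C_1,\dots,C_k$ are distinct cells of $\pi$. Their closed span is $G_\pi=\bigotimes_{C\in\pi}(\C\oplus\h_C)$, and it increases with $\pi$.

The union of the $G_\pi$ is dense. Indeed, $Z_0H=\C\Omega$, and a vector $\psi$ in the range of $Z_k-Z_{k-1}$ is the limit of $\psi_\pi=1_{\{n_\pi=k\}}\psi$. Each component of $\psi_\pi$ has $k$ occupied cells, and still has $k$ after any refinement. So in every partition of an occupied cell exactly one part is occupied, which means that $\psi_\pi\in G_\pi$.

The same spaces, with the same inclusions, lie in $\Gamma(\h)$. They are dense there too, since $\max_C\|f_C\|\to0$ and therefore
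\begin{equation}
\Big\|\ex(f)-\bigotimes_C(1\oplus f_C)\Big\|^2=e^{\|f\|^2}-\prod_C(1+\|f_C\|^2)\to0. \label{approx}
\end{equation}
The resulting unitary $H\to\Gamma(\h)$ is a tensor product over $A,\bar A$ for every $A$.
\end{proof}

The description of $\h$ and of the vectors (\ref{prod}) is intrinsic. So a unitary or antiunitary map of Fock spaces which preserves the vacuum and every $R_A$ has the form $\Gamma(v)$, where $v$ intertwines the spectral measures.

A von Neumann algebra $N$ on $\Gamma(\h)$ will be called a \emph{Fock noise} if $N=\bigotimes_{C\in\pi}N_C$ for every $\pi$, where $N_A=N\cap R_A$. Here we allow $N_A=\C$. The commutant of a Fock noise is a Fock noise. The vacuum slice maps $\Phi_A$, defined by
\begin{equation*}
\ip{\ex(f)}{\Phi_A(x)\ex(g)}=\ip{\ex(f_A)}{x\,\ex(g_A)}\,e^{\ip{f_{\bar A}}{g_{\bar A}}},
\end{equation*}
project $N$ onto $N_A$. They are pointwise weakly continuous along monotone sequences in $\B$, so every Fock noise satisfies (C).

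To pass to a general noise we use the standard form $(N,L^2(N),J)$ with its positive cone \cite{H,Tak}. We recall the properties needed.
\begin{itemize}
\item One has $JNJ=N'$, and $JzJ=z^*$ for central $z$.
\item Each normal state has a unique vector in the cone. If that vector is cyclic and separating, its modular conjugation is $J$.
\item Each isomorphism has a unique unitary implementation preserving the cones.
\item For a projection $r\in N$, the corner $rNr$ acts faithfully on $rJrJL^2(N)$, and the restrictions of $J$ and of the cone give its standard form.
\item Standard forms are compatible with tensor products, and products of vectors in the cones lie in the cone.
\end{itemize}

\begin{proposition}\label{P1}
Every quantum noise has a product state. For each product state $\varphi$, the standard form of the noise is a Fock noise whose vacuum is the vector of $\varphi$ in the cone, and $J=\Gamma(j)$ for a conjugation $j$ commuting with $E$.
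\end{proposition}

\begin{proof}
By (I) we have $L^2(N)=\bigotimes_{C\in\pi} L^2(N_C)$, compatibly with refinement. The factors $R_A=\mathcal{B}(L^2(N_A))\otimes1$ satisfy (I). They contain $N_A$ and $JN_AJ$, and $N\cap R_A=N_A$.

Let $A_n\downarrow0$ and $x\in\bigcap R_{A_n}$. Then $x$ commutes with all $JN_{\bar A_n}J$, hence with $N'$. So $x\in\bigcap N_{A_n}=\C$. If $A_n\uparrow A$, the commutant of $\bigcup R_{A_n}$ in $R_A$ is $\bigcap R_{A\setminus A_n}=\C$. Thus $(R_A)$ satisfies (C).

A factorizable unit vector given by Theorem \ref{T1} defines a product state on $N$. The vector in the cone of any product state is factorizable, and can be taken as the vacuum. Finally, $J$ preserves this vector and every $R_A$.
\end{proof}

\section{Decomposition of thermal noises}

From now on $\B$ carries the measure $\mu$, the vacuum of $\Gamma(\h)$ is $\Omega$, its state is $\varphi$, and $\Pi$ is the projection onto the one-particle space $\h$.

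Consider the quadruples $a=(X,\xi,\eta,\alpha)$, where $X\in\mathcal{B}(\h)$ commutes with $E$, $\xi,\eta\in\h$ and $\alpha\in\C$. Scalars act antilinearly on $\eta$. These form a subalgebra of the Hudson--Parthasarathy It\^o algebra of \cite{B98}, with
\begin{equation*}
a\cdot a_1=(XX_1,\;X\xi_1,\;X_1^*\eta,\;\ip{\eta}{\xi_1}),\qquad a^\star=(X^*,\eta,\xi,\bar\alpha),
\end{equation*}
and with death element $d=(0,0,0,1)$. As in \cite{B98} we write $i(a)=X$ and $k(a)=\xi$. The exponential representation \cite{B92} is defined on exponential vectors by
\begin{equation*}
V(a)\ex(g)=e^{\alpha+\ip\eta g}\,\ex(g+Xg+\xi).
\end{equation*}
The operator $V(a)$ determines $a$ modulo $2\pi\mathrm{i}\mathbb{Z}d$. On exponential vectors,
\begin{equation}
V(a)V(b)=V(a+b+a\cdot b),\qquad V(a)^*=V(a^\star). \label{mult}
\end{equation}
For a unitary $u$ commuting with $E$, the Weyl operator
$$W(u,\xi)=V(u-1,\;\xi,\;-u^*\xi,\;-\tfrac12\|\xi\|^2)$$
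is unitary. We put $W(\xi)=W(1,\xi)$.

\begin{definition}
The \emph{It\^o algebra} $\fa=\fa(N)$ of a Fock noise $N$ is the linear span of the quadruples $a$ for which $V(a)$ is bounded and belongs to $N$.
\end{definition}

By (\ref{mult}) it is a $\star$-algebra containing $d$. A bounded $V(a)$ is factorizable, and $\Phi_A(V(a))=V(E(A)X,\xi_A,\eta_A,\alpha)$. So $i(\fa)$ and $k(\fa)$ are stable under multiplication by $E(A)$. The next two lemmas show that $\fa$ is large.

\begin{lemma}\label{L4}
Every bounded factorizable operator $x$ with $\varphi(x)\ne0$ has the form $V(a)$. Every factorizable vector is a multiple of an exponential vector.
\end{lemma}

\begin{proof}
We may assume $\varphi(x)=1$, so that $x=\prod_{C\in\pi}\Phi_C(x)$ for every $\pi$. Put $\xi=\Pi x\Omega$, $\eta=\Pi x^*\Omega$ and $Tg=\Pi xg-\ip\eta g\xi$ for $g\in\h$. If $f\in\h_A$ and $g\in\h_{\bar A}$, then $\ip f{xg}=\ip f\xi\ip\eta g$. So $T$ commutes with $E$. By (\ref{approx}),
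\begin{align*}
\ip{\ex(f)}{x\,\ex(g)}&=\lim_\pi\prod_C\big(1+\ip{f_C}\xi+\ip\eta{g_C}+\ip{f_C}{Tg}+\ip{f_C}\xi\ip\eta{g_C}\big)\\
&=\exp\big(\ip f\xi+\ip\eta g+\ip f{Tg}\big),
\end{align*}
because each of the scalar products is an atomless complex measure in $C$. Thus $x=V(T-1,\xi,\eta,0)$.

If $\psi\ne0$ is a factorizable vector, choose $g$ with $\ip{\ex(g)}\psi\ne0$. Then apply the first assertion to the operator $|W(g)^*\psi\rangle\langle\Omega|$.
\end{proof}

\begin{lemma}\label{L5}
For every Fock noise, $\overline{N\Omega}=\Gamma\big(\overline{k(\fa)}\big)$. More generally, $\overline{N\ex(g)}$ is the closed span of the vectors $\ex(g+f)$ with $f\in\{k(a)+i(a)g:a\in\fa\}$.
\end{lemma}

\begin{proof}
The projection onto $\overline{N\Omega}$ is factorizable and fixes $\Omega$. By Lemma \ref{L4} its range is a Fock space, necessarily the one over $\overline{\Pi N\Omega}$. This space contains $k(\fa)$, since $\Pi V(a)\Omega=e^\alpha k(a)$.

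For the converse, let $x=x^*\in N$ with $\|x\|\le\frac12$, and let $0<t\le1$. For the cells of a partition $\pi$ put
\begin{equation*}
x_C=\Phi_C(x)-\varphi(x),\quad \sigma_C=\|x_C\Omega\|,\quad u_C=e^{\mathrm{i}tx_C},\quad u_\pi=\prod_Cu_C\in N .
\end{equation*}
Then $\|x_C\|\le1$, and the orthogonal sum $\sum_Cx_C\Omega$ equals $1_{\{n_\pi=1\}}x\Omega$. In particular $\sum\sigma_C^2\le1$. Taylor's formula gives
\begin{equation*}
|\varphi(u_C)-1|\le\tfrac12t^2\sigma_C^2,\qquad \|(u_C-\varphi(u_C))\Omega-\mathrm{i}tx_C\Omega\|\le\tfrac12t^2\sigma_C .
\end{equation*}
So the product of the $\varphi(u_C)$ over any set of cells is within $t^2/2$ of $1$. Now
\begin{equation*}
1_{\{n_\pi=1\}}u_\pi\Omega=\sum_C\Big(\prod_{D\ne C}\varphi(u_D)\Big)(u_C-\varphi(u_C))\Omega .
\end{equation*}
The term with index $C$ differs from $\mathrm{i}tx_C\Omega$ by at most $t^2\sigma_C$, and these differences are orthogonal. Since $\Pi\le1_{\{n_\pi=1\}}$, we obtain
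\begin{equation*}
|\varphi(u_\pi)-1|\le\tfrac12,\qquad\|\Pi u_\pi\Omega-\mathrm{i}t\,\Pi x\Omega\|\le t^2 .
\end{equation*}
A weak cluster point $u\in N$ of the $u_\pi$ is factorizable and obeys the same bounds. By Lemma \ref{L4}, $\Pi u\Omega\in k(\fa)$. Dividing by $t$ and letting $t\to0$ gives $\Pi x\Omega\in\overline{k(\fa)}$.

For general $g$, apply this to the Fock noise $W(g)^*NW(g)$. This conjugation leaves $i(a)$ unchanged and replaces $k(a)$ by $k(a)+i(a)g$.
\end{proof}

We now describe the Wiener and Poisson noises. Let $\h_w$ carry a spectral measure $E$. Let $K\subseteq\h_w$ be an $E$-invariant \emph{standard} subspace, that is, a closed real subspace with $K\cap\mathrm{i}K=0$ and $K+\mathrm{i}K$ dense. The \emph{Wiener noise} is Araki's algebra \cite{A}
\begin{equation*}
\mathcal{W}(K)=\{W(\mathrm{i}\xi):\xi\in K\}''\quad\text{on }\Gamma(\h_w).
\end{equation*}

Let $M$ be a von Neumann algebra with a spectral measure $E$ taking values in its centre. Let $\omega$ be a faithful normal semifinite weight on $M$, with GNS map $\Lambda:\fn\to\h_p=L^2(M,\omega)$, where $\fn=\{X:\omega(X^*X)<\infty\}$. The \emph{Poisson noise} (compare \cite{FM,CJ}) is
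\begin{equation*}
\mathcal{P}(M,\omega)=\{W(u,\Lambda(u-1)):u\in M\text{ unitary},\ u-1\in\fn\}''\quad\text{on }\Gamma(\h_p).
\end{equation*}
Both are Fock noises, since each generator is the product of its localizations, which are again generators.

Put $\h=\h_w\oplus\h_p$ and $\fm=\fn\cap\fn^*$, and let $M$ act as zero on $\h_w$. Let $s=j\delta^{1/2}$ be the polar decomposition of the closure of the map
$$\xi+\mathrm{i}\zeta+\Lambda(X)\mapsto\xi-\mathrm{i}\zeta+\Lambda(X^*),\qquad \xi,\zeta\in K,\ X\in\fm .$$
We use the following facts of modular theory \cite{RvD,Tak}. The group $\delta^{\mathrm{i}t}$ preserves $K$ and implements the modular group of $\omega$. The space $K$ consists of all $\xi\in\h_w$ for which $\ip{j\zeta}{\xi}$ is real for every $\zeta\in K$. For $X\in\mathcal{B}(\h_p)$ and $\xi\in\h_p$,
\begin{equation}
Xj\Lambda(Y)=jYj\xi\ \text{ for all }Y\in\fm\quad\Longleftrightarrow\quad X\in\fn\text{ and }\xi=\Lambda(X). \label{left}
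\end{equation}
Define
\begin{equation*}
\fa_0=\{(X,\xi,s\xi,\alpha):X\in\fm,\ \xi\in\Lambda(X)+K+\mathrm{i}K,\ \alpha\in\C\}.
\end{equation*}
In the language of \cite{B98} this is a thermal It\^o algebra. It is the orthogonal sum of the Brownian algebra $\{X=0\}$ and the L\'evy algebra $\{\xi=\Lambda(X)\}$.

For any quadruple $b=(Y,\xi,\eta,\alpha)$ put $b^j=(jYj,j\xi,j\eta,\bar\alpha)$, so that $\Gamma(j)V(b)\Gamma(j)=V(b^j)$. Then
\begin{equation}
a\cdot b^j=b^j\cdot a\qquad\text{for all }a,b\in\fa_0. \label{comm}
\end{equation}
The operator parts agree because $jMj$ commutes with $M$. The vector parts agree by (\ref{left}). Both scalar parts equal $\ip{k(b)}{\delta^{1/2}k(a)}$.

\begin{proposition}\label{P2}
The vacuum is cyclic and separating for $N=\mathcal{W}(K)\otimes\mathcal{P}(M,\omega)$, and $\fa(N)=\fa_0$.
\end{proposition}

\begin{proof}
The quadruples of the generators lie in $\fa_0$, because $-u^*\Lambda(u-1)=\Lambda(u^*-1)$. Together with $d$ they span $\fa_0$. Indeed, a self-adjoint contraction $X\in\fm$ equals $(u-u^*)/2\mathrm{i}$ with $u=(1-X^2)^{1/2}+\mathrm{i}X$, and $u-1\in\fn$. So $\fa_0\subseteq\fa(N)$, and $\Omega$ is cyclic by Lemma \ref{L5}. By (\ref{comm}), $\Gamma(j)N\Gamma(j)\subseteq N'$, so $\Omega$ is separating.

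Let $V(a)\in N$. It commutes with $V(b^j)$ whenever $V(b)$ is a generator. By (\ref{mult}) and linearity,
\begin{equation*}
i(a)jk(b)=ji(b)jk(a)\quad(b\in\fa_0),\qquad \ip{k(a^\star)}{j\zeta}=\ip{j\zeta}{k(a)}\quad(\zeta\in K).
\end{equation*}
The second identity comes from the scalar parts for the generators $W(\mathrm{i}t\zeta)$, $t\in\mathbb{R}$. Both identities are linear in $a$, so they hold on $\fa(N)$.

Take $a=a^\star\in\fa(N)$. The first identity shows that $i(a)$ vanishes on $\h_w$. With (\ref{left}) it also shows that $i(a)\in\fm$ and that the $\h_p$-component of $k(a)$ is $\Lambda(i(a))$. The second shows that the $\h_w$-component lies in $K$. Hence $a\in\fa_0$.
\end{proof}

We call a noise \emph{thermal} if it has a faithful product state. By Proposition \ref{P1} it is then a Fock noise with cyclic and separating vacuum. The algebraic splitting in the next proof, into the span of products and its orthogonal complement, is Belavkin's \cite{B98,B98b}.

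\begin{theorem}\label{T2}
Let $N$ be a Fock noise on $\Gamma(\h)$ with cyclic and separating vacuum. Then $\h=\h_w\oplus\h_p$ and
$$N=\mathcal{W}(K)\otimes\mathcal{P}(M,\omega),$$
where $M$ is the weak closure of $i(\fa(N))$. The modular conjugation of $(N,\Omega)$ restricts on $\h_p$ to that of $(M,\omega)$.
\end{theorem}

\begin{proof}
The modular group and conjugation of $(N,\Omega)$ factorize and fix $\Omega$. So they are $\Gamma(\delta^{\mathrm{i}t})$ and $\Gamma(j)$, with $\delta^{\mathrm{i}t}$ and $j$ commuting with $E$. The Tomita operator is reduced by $\Pi$, and its part in $\h$ is $s=j\delta^{1/2}$. Since it takes $V(a)\Omega$ to $V(a^\star)\Omega$ for $V(a)\in N$, we have
\begin{equation*}
sk(a)=k(a^\star),\qquad a\in\fa .
\end{equation*}
The space $\mathcal{D}=k(\fa)$ is dense by Lemma \ref{L5}. If $k(a)=0$, then $i(a)^*k(b)=sk(b^\star\cdot a)=0$ for all $b\in\fa$, so $i(a)=0$. Thus $\mathcal{D}$ inherits the product and the involution of $\fa$. The modular automorphisms of $N$ act on $\fa$, so the $\delta^{\mathrm{i}t}$ are automorphisms of $\mathcal{D}$.

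Let $p$ be the unit of $M$. Put $\h_p=p\h$ and $\h_w=(1-p)\h$. The $E(A)p$ are central projections of $M$. The span $\mathcal{D}^2$ of all products is dense in $\h_p$, lies in the domain of $\delta^{1/2}$, and is invariant under $\delta^{\mathrm{i}t}$. Hence $\h_p$ reduces $\delta$, and $\mathcal{D}^2$ is a core for $\delta^{1/2}$ on $\h_p$. Since $s\mathcal{D}^2=\mathcal{D}^2$, it follows that $j\h_p=\h_p$. Therefore $K=\{\xi\in\h_w:s\xi=\xi\}$ is an $E$-invariant standard subspace of $\h_w$.

On $\mathcal{D}^2$ the left multiplications form a bounded nondegenerate $*$-representation, and the involution is closable, with closure $s|_{\h_p}$. So $\mathcal{D}^2$ is a left Hilbert algebra. Its left von Neumann algebra is an ideal of $M$ containing $p$, and hence equals $M$. By \cite[Ch.~VII]{Tak} it defines a faithful normal semifinite weight $\omega$ on $M$, with modular conjugation $j|_{\h_p}$ and with $\Lambda(i(b\cdot a))=i(b)k(a)$.

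Let $i(b)$ tend to $p$ boundedly in the strong$^*$ topology. As $\Lambda$ is closed, we get $i(a)\in\fn$ and $\Lambda(i(a))=pk(a)$ for all $a\in\fa$. Hence $\fa\subseteq\fa_0$, where $\fa_0$ is built from $K,M,\omega$.

By Takesaki's theorem \cite[IX.4.2]{Tak}, a von Neumann subalgebra of $N$ equals $N$ if it is invariant under the modular group and has $\Omega$ as a cyclic vector. We use this twice. The algebra generated by the operators $V(a)\in N$ is invariant. It is a Fock noise with It\^o algebra $\fa$, so $\Omega$ is cyclic for it by Lemma \ref{L5}. Hence it equals $N$, and the corresponding $V(a^j)$ generate $N'$.

By (\ref{comm}), $\mathcal{W}(K)\otimes\mathcal{P}(M,\omega)$ commutes with $N'$, and so lies in $N$. It is invariant, and $\Omega$ is cyclic for it by Proposition \ref{P2}. So it equals $N$ as well.
\end{proof}

\section{Vacuum and thermal parts of a noise}

Let $N$ be any noise, in the standard form given by Proposition \ref{P1}. Its product state need not be faithful. Write $\fa=\fa(N)$ and $\fa'=\fa(N')=\fa^j$.

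\subsection{The vacuum part}
The \emph{vacuum noise} over a Hilbert space $\h_v$ with a spectral measure is $\mathcal{V}(\h_v)=\mathcal{B}(\Gamma(\h_v))$.

Call $\h_0=(k(\fa)+i(\fa)\h)^\perp$ the \emph{idle subspace} of a Fock noise. It is $E$-invariant. We claim that it is the largest closed subspace such that $N$ acts trivially on the first factor of $\Gamma(\h_0)\otimes\Gamma(\h_0^\perp)$.

Any subspace with this property is clearly orthogonal to $k(\fa)$ and to $i(\fa)\h$. Conversely, let $x\in N$ and $f\in\h_0$. By Lemma \ref{L5} there is an operator $x_f$ such that $x(\ex(f)\otimes\psi)=\ex(f)\otimes x_f\psi$ for all $\psi\in\Gamma(\h_0^\perp)$. Comparing with $x^*$ and using $\ip{\ex(g)}{\ex(f)}\ne0$, we find $x_f=((x^*)_g)^*$ for all $f,g\in\h_0$. So $x_f$ does not depend on $f$, which proves the claim.

Put $\h_v=j\h_0$. This is the idle subspace of $N'$, so $N$ contains $\mathcal{V}(\h_v)\otimes1$. In particular $\h_v\subseteq k(\fa)$, and $\h_v\perp\h_0$. Thus
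\begin{equation}
\h=\h_v\oplus j\h_v\oplus\h_1,\qquad N=\mathcal{V}(\h_v)\otimes1\otimes N^{(1)}. \label{split}
\end{equation}
Here $N^{(1)}$ is a Fock noise on $\Gamma(\h_1)$ with zero idle subspace. It is the corner of $N$ by the vacuum projection of $\mathcal{V}(\h_v)$. So it is again in standard form, with its vacuum in the cone.

\subsection{The thermal part}
It remains to show that $N^{(1)}$ is thermal.

\begin{proposition}\label{P3}
If the idle subspace of $N$ is zero, then some exponential vector is cyclic and separating for $N$.
\end{proposition}

\begin{proof}
Let $M$ be the weak closure of $i(\fa)$, with unit $p$. The weak closure of $i(\fa')$ is $jMj$. By (\ref{mult}) these two algebras commute, and
\begin{equation}
i(a)k(a')=i(a')k(a),\qquad a\in\fa,\ a'\in\fa'. \label{cross}
\end{equation}
Lemma \ref{L5} has the following consequence.
\begin{itemize}
\item[($*$)] If a projection $r$ commutes with $M$ and $E$ and annihilates $k(\fa)$, then $\Gamma(1-r)\in N'$. In particular $(r,0,0,0)\in\fa'$ and $r\in jMj$.
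\end{itemize}
Indeed, $N\ex(g)\subseteq\Gamma((1-r)\h)$ for all $g\in(1-r)\h$. The same statement holds with $N$ and $N'$ exchanged.

Let $q'$ be the projection onto $k(\fa)^\perp$, and let $q=jq'j$, the projection onto $k(\fa')^\perp$. By ($*$), $\hat q=(q,0,0,0)\in\fa$, $q\in M$ and $q'\in jMj$. The idle subspace is the range of $q'(1-p)$. So $q'\le p$ and $q\le jpj$.

\emph{Step 1. A central projection $z$ of $M$ with $z\,jzj=0$ is zero.}

The support of $\varphi$ in $N$ is $\Gamma(1-q)$, by Lemma \ref{L5} for $N'$. The corresponding corner $N^\circ$ acts faithfully on $\Gamma(\h^\circ)$, where $\h^\circ=(1-q)(1-q')\h$. It is a Fock noise with cyclic and separating vacuum, and its modular conjugation is the restriction of $J$.

The restriction isomorphism from the corner onto $N^\circ$ is a tensor product over every $A,\bar A$. So the factorizable elements of $N^\circ$ are exactly the compressions of the factorizable elements of $N$. By Lemma \ref{L4}, $i(\fa(N^\circ))$ is the compression of $i(\fa)$ to $\h^\circ$.

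The projection $z$ commutes with $q$ and $q'$. Its restriction to $\h^\circ$ is therefore a central projection of the weak closure of $i(\fa(N^\circ))$. By Theorem \ref{T2} this restriction commutes with $j$. Since $z\,jzj=0$, we get $z\h^\circ=0$.

This says that $z(1-q)k(\fa)=0$. Applying $i(a')$ and using (\ref{cross}) gives $z(1-q)i(\fa)k(\fa')=0$, that is, $z(1-q)M(1-q)=0$. As $z\in M$, it follows that $z\le q$, so $zk(\fa')=0$. By (\ref{cross}) again,
$$i(a')zk(a)=i(a)zk(a')=0 .$$
Since $z\le q\le jpj$, this implies $zk(\fa)=0$. Both forms of ($*$) now apply to $z$, so $\Gamma(1-z)$ is central in $N$ and commutes with $J$. Therefore $z=jzj$, and $z=0$.

\emph{Step 2. There is $g\in qq'\h$ with $jg=g$ and $\overline{Mg}=q'\h$.}

Choose a maximal family of unit vectors $g_n=jg_n\in qq'\h$ for which the projections $r_n'$ onto $\overline{Mg_n}$ are mutually orthogonal. We have $r_n'\le q'$, so $r_n'\in jMj$ by ($*$). Also $r_n'g_n=g_n$, because $q'\le p$. Thus the $jr_n'j$ are orthogonal projections in $M$, and $jr_n'jg_n=g_n$. For $g=\sum2^{-n}g_n$ it follows that $\overline{Mg}$ is the range of $\sum r_n'$.

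Put $r'=q'-\sum r_n'\in jMj$ and $r=jr'j\in M$. The range of $rr'$ is $j$-invariant. If it were nonzero, it would contain a $j$-fixed unit vector, which could be added to the family. So $rr'=0$.

Let $z$ be the central support of $r$ in $M$. Since $M$ and $jMj$ commute, we get first $zr'=0$ and then $z\,jzj=0$. By Step 1, $r=0$, and so $r'=0$.

\emph{Step 3.} Put $k_g(a)=k(a)+i(a)g$. Since $qg=g$ and $k(\hat q)=0$,
\begin{equation*}
k_g(a\cdot\hat q)=i(a)g,\qquad k_g(a-a\cdot\hat q)=k(a).
\end{equation*}
So $k_g(\fa)$ is dense in $q'\h\oplus(1-q')\h=\h$. By Lemma \ref{L5} the vector $\ex(g)$ is cyclic. It is fixed by $J$, so it is also separating.
\end{proof}

We can now state the general L\'evy--It\^o theorem.

\begin{theorem}\label{T3}
Every quantum noise is isomorphic to a product
\begin{equation*}
\mathcal{V}(\h_v)\otimes\mathcal{W}(K)\otimes\mathcal{P}(M,\omega).
\end{equation*}
Conversely, every such product is a noise, provided that its spectral measure vanishes on no $A\neq0$.

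Two such noises are isomorphic if and only if there are unitaries $\h_v\to\tilde\h_v$, $\h_w\to\tilde\h_w$ and $v:\h_p\to\tilde\h_p$, all intertwining the spectral measures, and a vector $g\in\h_p$, such that the second unitary maps $K$ onto $\tilde K$, and
\begin{equation}
v\fm v^*=\tilde\fm,\qquad\tilde\Lambda(vXv^*)=v(\Lambda(X)+Xg)\quad\text{for all }X\in\fm. \label{equiv}
\end{equation}

The noise is thermal if and only if $\h_v=0$. In that case any faithful product state can be taken to the vacuum state, and it determines $K$ and $(M,\omega)$ up to isomorphism.
\end{theorem}

\begin{proof}
Split the noise as in (\ref{split}). By Proposition \ref{P3} some $W(g)^*N^{(1)}W(g)$ has a cyclic and separating vacuum, and Theorem \ref{T2} gives the decomposition. Conversely, the product is a Fock noise, so it satisfies (I) and (C). Its vacuum is cyclic, so $N_A\ne\C$ when $E(A)\ne0$.

By Proposition \ref{P2}, the standard form of (\ref{main}), with its factorization, is the Fock space over $\h_v\oplus\h_v^\dagger\oplus\h_w\oplus\h_p$. Here $\h_v^\dagger$ is the conjugate space. The idle subspaces of $N$ and $N'$ are $\h_v^\dagger$ and $\h_v$ respectively.

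The standard implementation $U$ of an isomorphism of noises is a tensor product over every $A,\bar A$. So $U^*\tilde\Omega$ is factorizable, and by Lemma \ref{L4} it is a multiple of some $\ex(g)$. By the remark after Theorem \ref{T1}, $U=\Gamma(v)W(g)^*$ up to a phase, with $v$ intertwining the spectral measures. This $v$ preserves the two idle subspaces. So it maps $\h_v$ onto $\tilde\h_v$, and $U$ induces an isomorphism of the thermal factors.

On their It\^o algebras, which are given by Proposition \ref{P2}, this isomorphism acts by
$$i(a)\mapsto vi(a)v^*,\qquad k(a)\mapsto v(k(a)+i(a)g).$$
The operator parts give $v\fm v^*=\tilde\fm$, and hence $v\h_p=\tilde\h_p$. The vector parts give (\ref{equiv}), with $g$ replaced by its component in $\h_p$. The self-adjoint elements with $i(a)=0$ give $vK=\tilde K$. Conversely, if (\ref{equiv}) holds, conjugation by $\Gamma(v)W(g)^*$ takes the generators of $\mathcal{P}(M,\omega)$ onto those of $\mathcal{P}(\tilde M,\tilde\omega)$, up to phases. The other two factors are matched by second quantization.

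If a faithful product state is given, Proposition \ref{P1} and Theorem \ref{T2} give a decomposition with $\h_v=0$ in which it is the vacuum state. By the uniqueness just proved, $\h_v=0$ in every decomposition. If $\h_v=0$, the vacuum state is faithful by Proposition \ref{P2}. Finally, an isomorphism preserving the vacuum states has $U\Omega=\tilde\Omega$. Then $g=0$, and (\ref{equiv}) says that $v$ carries $\omega$ to $\tilde\omega$.
\end{proof}

\begin{example}
Let $N$ be commutative. Then the noise is a continuous product of measure classes, for which no independent probability is given in advance. Theorem \ref{T3} forces $\h_v=0$. So there is an equivalent probability under which disjoint regions are independent.

Commutativity also forces the scalar product to be real on $K$, and $M=L^\infty(Y,\omega)$ for a measure space $Y$. Under the Wiener--It\^o chaos isomorphisms, $\mathcal{W}(K)$ is generated by the Gaussian field over $K$, and $\mathcal{P}(M,\omega)$ by the Poisson random measure on $Y$ with intensity $\omega$. Thus Tsirelson's solution of Feldman's problem extends from probability spaces to measure classes. Condition (\ref{equiv}) says that the two intensities can be identified so as to be equivalent and at finite Hellinger distance.
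\end{example}

\begin{example}
Let $N$ have a faithful tracial product state. Then $\delta=1$ in Theorem \ref{T2}. So $\omega$ is a trace, the scalar product is real on $K$, and $\mathcal{W}(K)$ is central. All the noncommutativity of a tracial noise therefore comes from its jumps. If $N$ is a factor of type II$_1$, its trace is automatically a product state. Hence every noise structure on such a factor is purely Poisson.

Now let $\B$ be the measure algebra of $[0,1]$, and let $M=L^\infty[0,1]\otimes M_0$ and $\omega=\lambda\,\mathrm{d}t\otimes\operatorname{Tr}$ with $\lambda>0$. If $M_0$ is finite dimensional, as for the finite group algebras of \cite{B98}, all intensities $\lambda$ give isomorphic noises. One takes $g=\tilde\omega^{1/2}-\omega^{1/2}$ in the standard form of $M$.

If $M_0=\mathcal{B}(\ell^2)$, different intensities give non-isomorphic noises. Indeed, the map $X\mapsto vXv^*$ fixes the centre, so it preserves the ranks of projections. Taking norms in (\ref{equiv}) for a projection of constant rank $n$ gives
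$$\big|\sqrt{\tilde\lambda n}-\sqrt{\lambda n}\big|\le\|g\|\qquad\text{for all }n,$$
and hence $\tilde\lambda=\lambda$.
\end{example}

\end{document}
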